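# Nested Catalan tables and the Schwinger–Dyson equation of the Itzykson–Zuber model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Schwinger–Dyson equation of a unitary matrix integral is known to have a unique solution at small coupling. We prove that for the Itzykson–Zuber interaction, and for any tree of such interactions, the positive solution is unique at every coupling and for all bounded spectra. The mixed moments of two coupled matrices are sums over nested Catalan tables, built from a two-point function which we express through an Euler flow. It follows that the orthogonal model converges to the same limit as the unitary one, and that the Langevin dynamics of the Itzykson–Zuber model has no macroscopic metastable states.

## 1. Introduction

Let $A,B$ be real symmetric ($\beta=1$) or Hermitian ($\beta=2$) $N\times N$-matrices, and let $\mathcal G$ be $SO(N)$ or $U(N)$, respectively. The Itzykson–Zuber model is the probability measure

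$$d\mathbb P_{A,B}(U)=\frac1Z\exp\Big(\frac{\beta N}{2}\operatorname{Tr}(AX)\Big)\,dU,\qquad X=UBU^*,\tag{1}$$

where $dU$ is the Haar measure of $\mathcal G$. The coupling constant is absorbed in $A$. Suppose that $A,B$ stay bounded as $N\to\infty$. Then every limit point $(a,b_0,u)$ of $(A,B,U)$, in the sense of normalised traces $\tau=\lim\frac1N\operatorname{Tr}$ of words $P$, solves the Schwinger–Dyson equation

$$\sum_{P=P_1uP_2}\tau(P_1)\tau(uP_2)-\sum_{P=P_1u^*P_2}\tau(P_1u^*)\tau(P_2)=\tau(P[a,b]),\qquad b=ub_0u^*.\tag{2}$$

Collins, Guionnet and Maurel-Segala [4] derived such equations for all polynomial interactions and proved uniqueness of the solution for small coupling. The topological expansion of [12] concerns the same regime. For large coupling, Schwinger–Dyson equations only express that a free energy is stationary. They can have many positive solutions, already for one Hermitian matrix, and this is a main obstacle in the study of matrix models at low temperature [11].

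What is known about (1) at large coupling was obtained by other means. The limiting free energy was found by Matytsin [15] and established by Guionnet and Zeitouni [13]. Guionnet [10] showed that the minimiser of their variational problem is unique, is a free Brownian bridge, and solves the Euler equation with negative pressure. This determines the limiting spectra of $(1-t)A+tX$. Belinschi, Guionnet and Huang [1] proved that the expected mixed moments of $(A,X)$ converge for $\beta=2$, where exact formulae at finite $N$ also exist [9]. These results describe the equilibrium state. They do not exclude other solutions of (2), and the convergence theorem of [1] does not cover $\beta=1$.

Our starting point is a combinatorial result of de Jong, Hock and Wulkenhaar [5]. For the quartic matrix model of noncommutative quantum field theory they solved the recurrence

$$G_{0\dots 2n-1}=\sum_{l=1}^{n-1}\frac{G_{0\dots2l-1}\,G_{2l\dots2n-1}-G_{1\dots2l}\,G_{0,2l+1\dots2n-1}}{(E_0-E_{2l})(E_1-E_{2n-1})}\tag{3}$$

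in terms of the two-point function, as a sum over nested Catalan tables. They pointed out that (3) also occurs in the formal two-matrix model [8]. We show that (3) holds for *every* solution of (2), and that it is inherited along the free Brownian bridge from $a$ to $b$. Its case $n=2$ then forces the density $\rho_t$ and the velocity $v_t$ of the bridge to solve the Euler equation, with no variational principle involved. It also gives, for any $t\in(0,1)$,

$$1-\tau\Big(\frac1{z-a}\,\frac1{w-b}\Big)=\exp\Big(-\frac1{2\pi}\int_{\mathbb R}d\xi\int_{-\pi\rho_t(\xi)}^{\pi\rho_t(\xi)}\frac{d\eta}{(z-\xi+tp)(w-\xi-(1-t)p)}\Big),\tag{4}$$

where $p=v_t(\xi)+i\eta$. The Riemann–Hilbert problem behind (4) goes back to non-rigorous work on induced gauge theory [17, 6].

This lets us settle two questions. *Does the Schwinger–Dyson equation determine the large-$N$ limit when the coupling is not small? If so, what are the mixed moments?* Theorem 7.1 answers the first affirmatively, for arbitrary bounded spectra, including those with atoms and gaps. It applies to any number of matrices coupled along a tree, such as the matrix chain and the Potts model with prescribed spectra, and it yields almost sure convergence for both values of $\beta$. The answer to the second question is (4) inserted into the nested Catalan tables.

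Sec. 2 sets up the equation and Sec. 3 derives the recurrence. Sec. 4 follows it along the bridge, Sec. 5 proves uniqueness of weak Euler flows, and Sec. 6 recovers $u$ from the pair $(a,b)$. The main theorem is assembled in Sec. 7. In Sec. 8 we deduce that the Langevin dynamics of (1) reaches relative entropy $\varepsilon N^2$ in a time independent of $N$. Appendix A contains examples, one of which shows that positivity of $\tau$ is essential.

## 2. The Schwinger–Dyson equation

Fix a tree on $\{0,\dots,m\}$ in which each $i\ge1$ has a parent $i^-<i$, and real couplings $\theta_1,\dots,\theta_m$. Let $\mathbf D_N$ be a finite family of deterministic matrices, real if $\beta=1$, which is closed under adjoints and contains self-adjoint $A_0,\dots,A_m$. Put $X_0=A_0$ and $X_i=U_iA_iU_i^*$. On $\mathcal G^m$ consider

$$d\mathbb P\propto e^{S}\,dU_1\cdots dU_m,\qquad S=\frac{\beta N}2\sum_{i=1}^m\theta_i\operatorname{Tr}(X_{i^-}X_i).$$

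The model (1) is the case $m=1$, $\theta_1=1$.

All von Neumann algebras below carry a faithful normal tracial state $\tau$. For a word $P$ set

$$\partial_iP=\sum_{P=P_1u_iP_2}P_1\otimes u_iP_2-\sum_{P=P_1u_i^*P_2}P_1u_i^*\otimes P_2 .$$

**Definition 2.1 (solution).** Let $a_0,\dots,a_m$ be self-adjoint elements of a von Neumann algebra $\mathcal D$. For unitaries $u_1,\dots,u_m$ in a larger one, put $x_0=a_0$, $x_i=u_ia_iu_i^*$ and $h_i=\theta_ix_{i^-}+\sum_{j^-=i}\theta_jx_j$. The unitaries form a *solution* if

$$(\tau\otimes\tau)(\partial_iP)=\tau(P[h_i,x_i]),\qquad i=1,\dots,m,\tag{5}$$

for all words $P$ in the $u_j,u_j^*$ and elements of $\mathcal D$. Solutions with the same traces of all words are identified.

Both sides of (5) are normal in each letter from $\mathcal D$. It is therefore enough to take these letters from a self-adjoint generating set.

Give $\mathcal G$ the metric $|K|^2=\operatorname{Tr}K^*K$ and write $\operatorname{tr}=\frac1N\operatorname{Tr}$. The letter $\mathbb Q$ denotes a probability measure with smooth positive density. Its relative Fisher information is $I(\mathbb Q|\mathbb P)=\int|\nabla\log\frac{d\mathbb Q}{d\mathbb P}|^2d\mathbb Q$. The next lemma is a variant of the usual integration by parts [4].

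**Lemma 2.2.** *Let $\Lambda$ be the left side of (5) minus the right side, evaluated on the matrices with $\operatorname{tr}$ in place of $\tau$. Then*

$$\|\Lambda\|_{L^2(\mathbb Q)}\le C\Big(N^{-1}+\sqrt{I(\mathbb Q|\mathbb P)/N^3}\Big),$$

*where $C$ depends only on $P$, the couplings and a bound on the norms in $\mathbf D_N$.*

*Proof.* Let $D_{kl}$ be the derivative along $U_i\mapsto e^{\epsilon K}U_i$. For $\beta=1$ take $K=e_{kl}-e_{lk}$, and for $\beta=2$ take $K=e_{kl}$ by complex-linear extension. Put $V=\sum_{k,l}P_{kl}D_{kl}$.

We have $\sum_{k,l}(Ye_{kl}Y')_{kl}=\operatorname{Tr}Y\operatorname{Tr}Y'$, whereas $\sum_{k,l}(Ye_{lk}Y')_{kl}$ is a single trace. Hence $\sum D_{kl}P_{kl}=N^2(\operatorname{tr}\otimes\operatorname{tr})(\partial_iP)+O(N)$. If $H_i$ is the matrix corresponding to $h_i$, then $VS=N\operatorname{Tr}(P[X_i,H_i])$ for both values of $\beta$. So the divergence of $V$ with respect to $\mathbb P$ is $N^2\Lambda+O(N)$.

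Moreover $|Vf|\le C\sqrt N|\nabla f|$ and $|\nabla\Lambda|\le C/\sqrt N$. Integrating the divergence against $\overline\Lambda\,d\mathbb Q$ by parts gives

$$N^2\|\Lambda\|^2\le CN\|\Lambda\|+C+C\sqrt{N\,I(\mathbb Q|\mathbb P)}\,\|\Lambda\|.\qquad\square$$

**Definition 2.3 ($\theta$-pair).** Let $\theta\neq0$ be real. Self-adjoint elements $a,b$ form a *$\theta$-pair* if for all words $P$ in $a,b$

$$\theta\,\tau(P[a,b])=\sum_{P=P_1aP_2}\big(\tau(P_1a)\tau(P_2)-\tau(P_1)\tau(aP_2)\big).\tag{6}$$

The same sum taken over all letters of $P$ telescopes to zero. Thus $(b,a)$ is again a $\theta$-pair. For the same reason (2) makes $(a,b)$ a $1$-pair, since $\partial b=1\otimes b-b\otimes1$. In Voiculescu's language [20], (6) says that the liberation gradient is a multiple of the commutator.

A polynomial factor $f(a)$ in $P=P_1f(a)P_2$ contributes $\tau(P_1f(a))\tau(P_2)-\tau(P_1)\tau(f(a)P_2)$ to (6). By uniform approximation, (6) extends in this form to products of continuous functions of $a$ and of $b$.

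## 3. The recurrence and its tables

**Definition 3.1 (correlation functions).** Let $(a,b)$ be a $\theta$-pair, and let $E_0,E_1,\dots$ be distinct numbers outside both spectra. Put $r_j=(E_j-a)^{-1}$ for even $j$ and $r_j=(E_j-b)^{-1}$ for odd $j$. For indices of alternating parity set

$$G_{j_1\dots j_{2n}}=\delta_{n,1}-\theta^{-1}\tau(r_{j_1}\cdots r_{j_{2n}}).$$

**Proposition 3.2.** *These functions satisfy (3) for $n\geq2$. The same holds with $0,\dots,2n-1$ replaced by any alternating sequence of distinct indices.*

*Proof.* By the symmetry between $a$ and $b$, it suffices to prove the first claim. Put

$$L_l(z)=\tau\big((z-a)^{-1}r_1\cdots r_{2l-1}\big),\qquad M_l(z)=\tau\big((z-a)^{-1}r_{2l+1}\cdots r_{2n-1}\big),$$

and $\Delta_lf=\frac{f(E_{2l})-f(E_0)}{E_0-E_{2l}}$. The operation $\Delta_l$ turns $(z-a)^{-1}$ into $r_0r_{2l}$.

We apply (6) to $P=r_0r_1\cdots r_{2n-1}r_0$. From $r_0[a,b]r_0=[r_0,b]$ and

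$$r_{2n-1}[r_0,b]r_1=(E_1-E_{2n-1})\,r_{2n-1}r_0r_1-r_{2n-1}r_0+r_0r_1$$

we obtain

$$\tau(P[a,b])=(E_1-E_{2n-1})\,\tau(r_0\cdots r_{2n-1})-\Delta_1M_1+\Delta_{n-1}L_{n-1}.$$

On the right of (6), the contributions of the two factors $r_0$ cancel. The factor $r_{2l}$ contributes $\Delta_lL_l\cdot M_l(E_0)-L_l(E_0)\,\Delta_lM_l$. In terms of $\hat L_l=\delta_{l,1}-L_l/\theta$ and $\hat M_l=\delta_{l,n-1}-M_l/\theta$, equation (6) becomes

$$(E_1-E_{2n-1})\,G_{0\dots2n-1}=\sum_{l=1}^{n-1}\big(\hat L_l(E_0)\,\Delta_l\hat M_l-\Delta_l\hat L_l\cdot\hat M_l(E_0)\big).$$

Writing out $\Delta_l$ gives (3). $\square$

We recall the solution of (3), with the tables grouped by their chord diagram.

**Definition 3.3 (pocket weights).** Put $\Omega(p_0;q_0)=1$ and

$$\Omega(p_0\dots p_k;q_0\dots q_k)=\sum_{j=1}^k\frac{\Omega(p_0\dots p_{j-1};q_0\dots q_{j-1})\;\Omega(p_j\dots p_k;q_j\dots q_k)}{(E_{p_0}-E_{p_j})(E_{q_0}-E_{q_k})}.$$

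A non-crossing pairing of $\{0,\dots,2n-1\}$, with chords written $(p,q)$ where $p<q$, has $n+1$ *pockets*:

- The outer pocket has weight $\Omega(p_1\dots p_k;q_1\dots q_k)$, where $(p_j,q_j)$ are the outermost chords from left to right.
- The pocket under a chord $(p,q)$ has weight $\Omega(q,p_1\dots p_k;\,p,q_1\dots q_k)$, where $(p_j,q_j)$ are the $k\ge0$ chords directly below $(p,q)$, from left to right.

**Theorem 3.4 (de Jong, Hock, Wulkenhaar [5, Thm. 5.5]).** *Functions with $G_{pq}=G_{qp}$ which obey the recurrence as in Proposition 3.2 are given by*

$$G_{0\dots2n-1}=\sum_{\text{non-crossing pairings}}\ \prod_{\text{chords }(p,q)}G_{pq}\prod_{\text{pockets}}\Omega.\tag{7}$$

Expanding the weights produces one monomial for each of the $\frac1n\binom{3n-2}{n-1}$ nested Catalan tables of length $n$. All mixed moments are coefficients of the functions $G_{0\dots2n-1}$ at infinity. So *the law of a $\theta$-pair is determined by its two-point function*.

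## 4. The free Brownian bridge

In this section $(a,b)$ is an arbitrary $1$-pair.

**Definition 4.1 (bridge).** Let $s$ be a semicircular element of variance one, free from $\mathcal N=W^*(a,b)$. For $0<t<1$ put

$$\kappa=1-t,\qquad\sigma=\sqrt{t\kappa},\qquad x=x_t=\kappa a+tb+\sigma s.$$

Let $\mathsf E$ be the conditional expectation onto $\mathcal N$. We use the free Wick rule: for words $Q$ in $s$ and elements of $\mathcal N$,

$$\mathsf E[sQ]=\sum_{Q=Q_1sQ_2}\tau(Q_1)\,\mathsf E[Q_2].\tag{8}$$

**Proposition 4.2.** *$(x,b)$ is a $\kappa^{-1}$-pair.*

*Proof.* We first check that (6) for $(a,b)$ remains true if $P$ also contains $s$ (compare [20]). By linearity it suffices to take $P=Q_0C_1Q_1\cdots C_kQ_k$ with $k\ge1$. Here the $C_j$ are centred polynomials in $s$, and the $Q_j$ are polynomials in $a,b$, centred for $0<j<k$. By freeness such a product has trace zero, whatever $Q_0$ and $Q_k$ are. Every term on either side of (6) contains the trace of such a product, so both sides vanish.

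Now let $P$ be a word in $x,b$ and put

$$D_y=\sum_{P=P_1xP_2}\big(\tau(P_1y)\tau(P_2)-\tau(P_1)\tau(yP_2)\big).$$

The first step gives $\tau(P[a,b])=\kappa D_a$. By (8), $\tau(P[s,b])=\tau(s(bP-Pb))=\sigma D_b$. Also $D_s=0$, because by (8) both halves of the sum equal $\sigma\sum_{P=Q_1xQ_2xQ_3}\tau(Q_1)\tau(Q_2)\tau(Q_3)$. Therefore

$$\tau(P[x,b])=\kappa^2D_a+\sigma^2D_b=\kappa(\kappa D_a+tD_b+\sigma D_s)=\kappa D_x.\qquad\square$$

Write $r(z)=(z-x)^{-1}$, $y(w)=(w-b)^{-1}$ and

$$g(z)=\tau(r(z)),\qquad\Phi(z,w)=1-\kappa\,\tau(r(z)y(w)).$$

From now on subscripts indicate evaluation at $z_j$ or $w_j$. For the pair $(x,b)$, the two tables with $n=2$ give

$$-\kappa(z_1-z_2)(w_1-w_2)\,\tau(r_1y_1r_2y_2)=\Phi(z_1,w_1)\Phi(z_2,w_2)-\Phi(z_2,w_1)\Phi(z_1,w_2).\tag{9}$$

We shall let $z_1,z_2$ collide in (9) twice: first across the spectrum, then away from it.

By Biane's theorem [2], $x$ has a continuous density $\rho=\rho_t$. Furthermore $g$ extends continuously to each closed half-plane, with boundary values $g_\pm$ satisfying $\operatorname{Im}g_\pm=\mp\pi\rho$.

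**Lemma 4.3.** *We have $|\tau(r(z)y)|\le\|y\|/\sigma$ for $y\in\mathcal N$ and $z\notin\mathbb R$. For each $\xi$ with $\rho(\xi)>0$ there is a state $\langle\cdot\rangle_\xi$ on $\mathcal N$ such that, for $z_{1,2}=\xi\pm i\epsilon$, $\epsilon\downarrow0$ and $y,y'\in\mathcal N$,*

$$\tau((r_2-r_1)y)\to2\pi i\rho\,\langle y\rangle_\xi,\qquad(z_1-z_2)\,\tau(r_1yr_2y')\to2\pi i\rho\,\langle y\rangle_\xi\langle y'\rangle_\xi .$$

*Proof.* Put $c=\kappa a+tb$, $\omega=z-\sigma^2g(z)$ and $q=(\omega-c)^{-1}$. We have $(z-c)r=1+\sigma sr$. Applying (8) to the Neumann series yields

$$\mathsf E[r]=q,\qquad\mathsf E[r_1yr_2]=q_1\big(y+\sigma^2\tau(r_1yr_2)\big)q_2\tag{10}$$

for large arguments. These identities extend analytically to all non-real arguments.

The imaginary part of $g=\tau(q)$ gives $\sigma^2\tau(qq^*)=1-\operatorname{Im}z/\operatorname{Im}\omega<1$. The bound follows by the Cauchy–Schwarz inequality.

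If $\rho(\xi)>0$, then $\operatorname{Im}\omega\to\pm\pi\sigma^2\rho\ne0$. Hence $q_{1,2}$ have norm limits $q_\pm$, with $q_-=q_+^*$ and $q_--q_+=2\pi i\sigma^2\rho\,q_+q_-$. So $\langle y\rangle_\xi:=\sigma^2\tau(q_+q_-y)$ is a state and the first limit holds. The second follows from (10) and $(z_1-z_2)r_1r_2=r_2-r_1$. $\square$

**Definition 4.4 (velocity, phase-space average).** Put

$$v_t(\xi)=\kappa^{-1}\big(\langle b\rangle_\xi-\xi\big)+\operatorname{Re}g_+(\xi)$$

where $\rho_t(\xi)>0$, and $v_t(\xi)=0$ elsewhere. For a function $\varphi(\xi,p)$ set

$$\langle\!\langle\varphi\rangle\!\rangle_t=\frac1{2\pi}\int d\xi\int_{-\pi\rho_t(\xi)}^{\pi\rho_t(\xi)}d\eta\;\varphi\big(\xi,v_t(\xi)+i\eta\big).$$

The functions $\rho$ and $v$ are jointly measurable and supported in a fixed interval. By Lemma 4.3 they are bounded, locally uniformly in $t\in(0,1)$.

**Proposition 4.5.** *For large $|z|$ and $|w|$,*

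$$\log\Phi(z,w)=-\kappa\,\Big\langle\!\!\Big\langle\frac1{(z-\xi)(w-\xi-\kappa p)}\Big\rangle\!\!\Big\rangle_t .\tag{11}$$

*Proof.* For large $|w|$, Lemma 4.3 shows that $\Phi$ is close to $1$ uniformly in $z$. So $\log\Phi(\cdot,w)$ is bounded and holomorphic off the spectrum of $x$, and it vanishes at infinity. By contour deformation and dominated convergence it equals $\frac1{2\pi i}\int\frac{J(\xi)\,d\xi}{\xi-z}$, where $J$ is its jump across the real axis. It remains to compute $J$.

If $\rho(\xi)=0$, then $J(\xi)=0$, because $|\Phi(z,w)-\Phi(\bar z,w)|\le2\|y(w)\|\,|\operatorname{Im}g(z)|$.

Let $\rho(\xi)>0$ and put $h(w)=\langle y(w)\rangle_\xi$, which is non-zero for large $|w|$. By Lemma 4.3 the boundary values satisfy $\Phi_+-\Phi_-=2\pi i\kappa\rho\,h$, and (9) tends to

$$(w_2-w_1)\,h(w_1)h(w_2)=h(w_1)\Phi_-(w_2)-h(w_2)\Phi_-(w_1).$$

Thus $\zeta=w-\Phi_-(w)/h(w)$ is independent of $w$. Letting $w\to\infty$ identifies it as

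$$\zeta=\langle b\rangle_\xi+\kappa g_-=\xi+\kappa(v+i\pi\rho).$$

Hence $\Phi_-=(w-\zeta)h$ and $\Phi_+=(w-\bar\zeta)h$. Consequently

$$J(\xi)=\log\frac{w-\bar\zeta}{w-\zeta}=\int_{-\pi\rho}^{\pi\rho}\frac{i\kappa\,d\eta}{w-\xi-\kappa(v+i\eta)}.\qquad\square$$

**Proposition 4.6.** *Let $\varphi$ be a polynomial in $\xi,p$ with coefficients smooth in $t\in(0,1)$. Then $\langle\!\langle\varphi\rangle\!\rangle_t$ is smooth in $t$, and*

$$\frac d{dt}\langle\!\langle\varphi\rangle\!\rangle_t=\langle\!\langle(\partial_t+p\,\partial_\xi)\varphi\rangle\!\rangle_t.\tag{12}$$

*Proof.* Let $|z|,|w|$ be large, and let a prime denote $\partial_z$. In (9) put $w_2=w$, take the coefficient of $w_1^{-1}$ and let $z_1,z_2\to z$. This gives

$$\tau(r(b-w)ry)=g'\Phi-g\Phi'.$$

Since $b-x=(b-w)+(w-z)+(z-x)$ and $\Phi'=\kappa\tau(r^2y)$, we get

$$\tau(r(b-x)ry)=g'\Phi-g\Phi'+\kappa^{-1}(w-z)\Phi'+\tau(ry).$$

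Next, $\dot x=\kappa^{-1}(b-x)+s/(2\sigma)$, and (8) gives $\tau(rsry)=2\sigma g\,\tau(r^2y)$. Inserting these into $\partial_t\Phi=\tau(ry)-\kappa\tau(r\dot xry)$ leaves

$$\partial_t\log\Phi=-g'-\kappa^{-1}(w-z)(\log\Phi)'.\tag{13}$$

Put $\gamma=\xi+\kappa p$, which is annihilated by $\partial_t+p\partial_\xi$. By (11) and $g=\langle\!\langle(z-\xi)^{-1}\rangle\!\rangle_t$, the right side of (13) is the average of

$$\frac{z-\gamma}{(z-\xi)^2(w-\gamma)}=(\partial_t+p\,\partial_\xi)\,\frac{-\kappa}{(z-\xi)(w-\gamma)}.$$

The coefficients of $\log\Phi$ at infinity are polynomials in $\kappa$ and the moments $\tau(x^jb^k)$, so they are smooth in $t$. Comparing coefficients in (13) proves (12) for $\varphi=\kappa\xi^j\gamma^k$. Every admissible $\varphi$ is a combination of these with smooth coefficients, and (12) is preserved under such combinations. $\square$

## 5. Euler flows

**Definition 5.1 (Euler flow).** Let $\mu,\nu$ be compactly supported probability measures. An *Euler flow from $\mu$ to $\nu$* is a pair of real measurable functions $(\rho,v)$ on $(0,1)\times\mathbb R$, bounded locally uniformly in $t$, with the following properties.

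- The $\rho_t$ are probability densities supported in a fixed interval. They tend weakly to $\mu$ as $t\to0$ and to $\nu$ as $t\to1$.
- Put $j=\rho v$ and $\Pi=\rho v^2-\frac{\pi^2}3\rho^3$. For every polynomial $\psi$, the integrals $\int\psi\rho\,d\xi$ and $\int\psi j\,d\xi$ are locally absolutely continuous in $t$, with derivatives $\int\psi'j\,d\xi$ and $\int\psi'\Pi\,d\xi$.

**Example 5.2.** The bridge of a $1$-pair with marginals $\mu,\nu$ is an Euler flow. Indeed, $x_t$ is norm continuous on $[0,1]$, and the two equations are (12) for $\varphi=\psi(\xi)$ and $\varphi=\psi(\xi)p$.

It is remarked in [10] that convexity would give uniqueness of Euler flows under additional regularity. The following argument needs none, and it allows regions where $\rho=0$. It is in the spirit of Tartar's div–curl method and of the monotonicity argument of Lasry and Lions [18, 14].

**Proposition 5.3.** *Two Euler flows from $\mu$ to $\nu$ have, for every $t$, the same $\rho_t$ and $j_t$ almost everywhere.*

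*Proof.* Call the flows $(\rho,v)$ and $(\tilde\rho,\tilde v)$, and let $\delta$ denote differences. The function $F(t,\xi)=\int_{-\infty}^\xi\delta\rho_t$ is bounded and supported in a fixed interval. Hence $D(t)=\frac12\int F^2d\xi$ is continuous on $[0,1]$, with $D(0)=D(1)=0$.

By polynomial approximation the equations hold for all smooth $\psi$. After mollification in $\xi$ they read $\partial_tF_\epsilon=-\delta j_\epsilon$ and $\partial_t\delta j_\epsilon=-\partial_\xi\delta\Pi_\epsilon$. Therefore

$$\frac{d^2}{dt^2}\,\frac12\int F_\epsilon^2\,d\xi=\int\big((\delta j_\epsilon)^2-\delta\rho_\epsilon\,\delta\Pi_\epsilon\big)\,d\xi.$$

Local boundedness allows us to let $\epsilon\to0$. Expanding the products, we find in the sense of distributions

$$D''(t)=\int\Big(\rho\tilde\rho\,(v-\tilde v)^2+\frac{\pi^2}3(\rho-\tilde\rho)(\rho^3-\tilde\rho^3)\Big)d\xi\ \ge0 .$$

A non-negative convex function which vanishes at both ends is zero. So $\delta\rho=0$, and then $\delta j=0$, almost everywhere. The moments of both are continuous in $t$, which gives the claim for every $t$. $\square$

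## 6. Freeness with amalgamation

We now recover $u$ from the pair $(a,b)$. Freeness with amalgamation appears in [1] in the description of equilibrium states. Here it is derived from (2) alone.

**Lemma 6.1.** *Let $\mu$ be a compactly supported probability measure on $\mathbb R$, and let $F(\xi,\eta)=\sum_{k=1}^nf_k(\xi)g_k(\eta)$ with bounded Borel functions $f_k,g_k$. If $F\,\mu\otimes\mu=(\xi-\eta)\,\Gamma$ for a finite complex measure $\Gamma$, then $\sum_kf_kg_k=0$ holds $\mu$-almost everywhere.*

*Proof.* Otherwise there is a set $T$ with $\mu(T)>0$ on which all $f_k,g_k$ are so nearly constant that $|F|\ge c>0$ on $T\times T$. Then

$$(\mu\otimes\mu)\{(\xi,\eta)\in T^2:|\xi-\eta|\le\epsilon\}\le c^{-1}\epsilon\,|\Gamma|\{0<|\xi-\eta|\le\epsilon\}=o(\epsilon).$$

Cut the support of $\mu$ into $O(1/\epsilon)$ intervals of length $\epsilon$. The Cauchy–Schwarz inequality bounds the left side below by a positive constant times $\epsilon\,\mu(T)^2$. This is a contradiction. $\square$

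**Proposition 6.2.** *Let $a,b_0\in\mathcal D$, and let $u$ satisfy (2) for all words in $u,u^*$ and $\mathcal D$. Then the traces of these words are determined by $(\mathcal D,\tau)$ and the law of $(a,b)$. Moreover $\tau(c[a,b])=0$ for all $c\in\mathcal D$.*

*Proof.* Let $\mathsf E_1,\mathsf E_2$ be the conditional expectations onto $W^*(a)$ and $W^*(b_0)$. Apply (2) to $f(a)Pg(a)$ with continuous $f,g$. The left side is the integral of $f\otimes g$ against $(\mathsf E_1\otimes\mathsf E_1)(\partial P)\,\mu\otimes\mu$, where $\mu$ is the law of $a$. The right side is its integral against $(\eta-\xi)\Gamma$, where

$$\int f\otimes g\;d\Gamma=\tau\big(f(a)Pg(a)b\big).$$

This $\Gamma$ is a finite measure, being a matrix element of the joint spectral measure of left and right multiplication by $a$ on $L^2(\tau)$. Lemma 6.1 gives

$$\sum_{P=P_1uP_2}\mathsf E_1[P_1]\,\mathsf E_1[uP_2]=\sum_{P=P_1u^*P_2}\mathsf E_1[P_1u^*]\,\mathsf E_1[P_2].\tag{14}$$

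If (2) is applied to $uPu^*$, its right side becomes $\tau(P[u^*au,b_0])$. The same argument, with $b_0$ in place of $a$, then yields

$$\sum_{P=P_1uP_2}\mathsf E_2[P_1u]\,\mathsf E_2[P_2]=\sum_{P=P_1u^*P_2}\mathsf E_2[P_1]\,\mathsf E_2[u^*P_2].\tag{15}$$

We combine these identities using $2\times2$-matrices. Let $\mathcal C=W^*(a)\oplus W^*(b_0)$ be embedded diagonally, with conditional expectation $\mathbf E[Y]=\operatorname{diag}(\mathsf E_1Y_{11},\mathsf E_2Y_{22})$. Let $\mathcal A=M_2(\mathcal D)$, and let $\mathcal B$ be the algebra generated by $\mathcal C$ and

$$\mathbf u=\begin{pmatrix}0&u\\u^*&0\end{pmatrix}.$$

For a word $P$ in $\mathbf u$ and $\mathcal A$, equation (14) for its entry $P_{11}$ and equation (15) for $P_{22}$ say that

$$\sum_{P=P_1\mathbf uP_2}\big(\mathbf E[P_1\mathbf u]\,\mathbf E[P_2]-\mathbf E[P_1]\,\mathbf E[\mathbf uP_2]\big)=0.$$

Since $\mathbf E$ is a $\mathcal C$-bimodule map, this sum telescopes within every factor from $\mathcal B$. For $y_k\in\mathcal B$ and $c_k\in\mathcal A$ we obtain

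$$\sum_{k=1}^n\big(\mathbf E[y_1c_1\cdots y_k]\,\mathbf E[c_k\cdots y_nc_n]-\mathbf E[y_1c_1\cdots c_{k-1}]\,\mathbf E[y_k\cdots y_nc_n]\big)=0.\tag{16}$$

As in the scalar case [20], this implies that $\mathbf E$ vanishes on alternating products of $\mathbf E$-centred elements of $\mathcal A$ and $\mathcal B$. We use induction on the length, starting from the trivial length one.

- For even length we may assume, by taking adjoints, that the product begins in $\mathcal B$. All terms of (16) except $-\mathbf E[y_1c_1\cdots y_nc_n]$ vanish by the induction hypothesis.
- For odd length $\ell\ge3$ and $d\in\mathcal C$, the product $dz_1\cdots z_\ell$ has the same trace as $(z_\ell dz_1)z_2\cdots z_{\ell-1}$. Centring the first factor leaves products of lengths $\ell-1$ and $\ell-2$. So this trace is zero for all $d$.

Thus $\mathcal A$ and $\mathcal B$ are free with amalgamation over $\mathcal C$, and their joint law is determined by the restrictions of $\mathbf E$ to each. The restriction to $\mathcal A$ is given. The diagonal entries of elements of $\mathcal B$ are, up to conjugation by $u$, sums of products of functions of $a$ and of $b$. So the restriction to $\mathcal B$ is determined by the law of $(a,b)$. Every word in $u,u^*,\mathcal D$ is a diagonal entry of a word in $\mathbf u$ and $\mathcal A$, which proves the first claim.

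Freeness of $ce_{11}\in\mathcal A$ and $be_{11}\in\mathcal B$ gives $\tau(cb)=\tau(c\,\mathsf E_1[b])$. Replacing $c$ by $[c,a]$ proves the second claim. $\square$

## 7. Uniqueness of the solution and the large-$N$ limit

**Theorem 7.1.**

1. *For compactly supported probability measures $\mu,\nu$, there is exactly one law of a $1$-pair with these marginals. Its two-point function is given by (4), for any $t\in(0,1)$ and large $|z|,|w|$, where $(\rho,v)$ is the unique Euler flow from $\mu$ to $\nu$. Its higher correlation functions are given by (7).*
2. *For every $\mathcal D$, every tree and all real couplings, the system (5) has at most one solution.*
3. *Let $\mathbf D_N$ be bounded in norm and converge in law to generators of $\mathcal D$. Then a solution exists. For $\beta=1$ and $\beta=2$, the normalised trace of every word in $U_i,U_i^*,\mathbf D_N$ converges almost surely under $\mathbb P$ to its value in this solution. The same limits hold in probability under any measures $\mathbb Q$ with $I(\mathbb Q|\mathbb P)=o(N^3)$.*

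*Proof.* **Step I: pairs.** Let $(a,b)$ be a $1$-pair with marginals $\mu,\nu$. By Example 5.2 and Proposition 5.3, the averages $\langle\!\langle\cdot\rangle\!\rangle_t$ depend only on $\mu$ and $\nu$.

The functions $\alpha=\xi-tp$ and $\gamma=\xi+\kappa p$ are annihilated by $\partial_t+p\partial_\xi$. By (12), the numbers $n_{jk}=\langle\!\langle\alpha^j\gamma^k\rangle\!\rangle_t$ do not depend on $t$. Since $\xi=\kappa\alpha+t\gamma$, we have $\langle\!\langle\xi^j\gamma^k\rangle\!\rangle_t\to n_{jk}$ as $t\to0$. At the same time $x_t\to a$ in norm. The coefficientwise limit of (11) is therefore

$$\log\Big(1-\tau\Big(\frac1{z-a}\,\frac1{w-b}\Big)\Big)=-\sum_{j,k\ge0}\frac{n_{jk}}{z^{j+1}w^{k+1}}.$$

This is (4). Proposition 3.2 and Theorem 3.4 now give all mixed moments in terms of $\mu,\nu$. This proves statement 1, apart from existence.

**Step II: trees.** We use induction on $m$, the case $m=0$ being trivial. The vertex $m$ is a leaf, so $h_m=\theta_mx_{m^-}$ belongs to $\mathcal D'=W^*(\mathcal D,u_1,\dots,u_{m-1})$. The $m$-th equation in (5) is thus (2) over $\mathcal D'$, with $a=h_m$ and $b_0=a_m$.

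By Proposition 6.2, $\theta_m\tau(P[x_m,x_{m^-}])=0$ for $P\in\mathcal D'$. Hence $u_1,\dots,u_{m-1}$ solve the system of the tree with the leaf removed, and their law over $\mathcal D$ is unique. In particular the marginals of the $1$-pair $(h_m,x_m)$ are fixed. Step I determines the law of this pair, and Proposition 6.2 determines the law of $u_m$ over $\mathcal D'$. This proves statement 2.

**Step III: existence and convergence.** For $\mathbb Q=\mathbb P$, Lemma 2.2 gives $\mathbb E|\Lambda|^2=O(N^{-2})$. By the Borel–Cantelli lemma, almost surely $\Lambda\to0$ for all words and all $i$. Laws of uniformly bounded families form a compact metrisable space, and each of them is realised in a von Neumann algebra by the GNS construction. So limit points exist, and all are solutions. By Step II they coincide.

If $I(\mathbb Q|\mathbb P)=o(N^3)$, then $\Lambda\to0$ in probability, and the same argument applies along subsequences. Finally, take $m=1$, $\theta_1=1$ and diagonal matrices formed from the quantiles of $\mu$ and $\nu$. This gives existence in statement 1. $\square$

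**Remark 7.2.** Differentiating $\frac2{\beta N^2}\log Z$ in the coupling and applying statement 3 recovers the existence of the limiting free energy and its independence of $\beta$ [13], without large deviations. Step II needs a leaf, and we make no claim for interaction graphs with cycles.

## 8. Absence of metastable states

We return to (1) and write $\mathbb P=\mathbb P_{A,B}$. A measure with small relative Fisher information is almost stationary for the Langevin dynamics. By Theorem 7.1 it has the equilibrium moments. We now show that its relative entropy $H(\mathbb Q|\mathbb P)$ is also small.

Throughout, $\|A\|,\|B\|\le R$ and $\|Y\|_2^2=\operatorname{tr}Y^*Y$. Constants $C$ depend only on $R$, and $N$ may run through any subsequence. We use three standard inequalities, in which $W_2$ is the Wasserstein distance.

- **(a)** The Haar measures of $SO(n)$ and $U(n)$ satisfy $H\le\frac Cn I$ for $n\geq3$ [16].
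- **(b)** On a compact connected manifold of non-negative Ricci curvature, $H(\mathbb Q)\le H(\mathbb Q')+W_2(\mathbb Q,\mathbb Q')\sqrt{I(\mathbb Q)}$ [19, Ch. 20]. Here and below, an omitted second argument of $H$ or $I$ means normalised volume.
- **(c)** If $\mathrm{Ric}-\operatorname{Hess}S\ge-K$ with $K>0$, the diffusion generated by $\Delta+\nabla S\cdot\nabla$ satisfies $H(\mathbb Q_t|\mathbb P)\le\frac{K}{2(1-e^{-2Kt})}W_2(\mathbb Q_0,\mathbb P)^2$ for every initial law [3].

**Lemma 8.1.** *If $I(\mathbb Q|\mathbb P)=o(N^3)$, then $\|\mathbb E_{\mathbb Q}X-\mathbb E_{\mathbb P}X\|_2\to0$.*

*Proof.* Let $M$ be this difference, and pass to a subsequence along which $(A,B,M)$ converges in law. By Theorem 7.1, $\operatorname{tr}(MX)$ has the same limit under $\mathbb Q$ and under $\mathbb P$. The difference of the two expectations is $\|M\|_2^2$. $\square$

Since the lemma holds for all sequences, it holds uniformly over $A,B$ of bounded norm.

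**Theorem 8.2.** *If $I(\mathbb Q|\mathbb P)=o(N^3)$, then $H(\mathbb Q|\mathbb P)=o(N^2)$.*

*Proof.* We may assume that $B$ is diagonal and that its spectral measure tends to some $\nu$.

**Step I: a nearby measure of small relative entropy.** We use Eldan's stochastic localisation [7]. Let $U$ have law $\mathbb Q$ and put $Y_r=rX+\Xi_r$ for $0\le r\le T$. Here $\Xi$ is an independent self-adjoint Brownian motion, with density proportional to $e^{-\beta N\operatorname{Tr}\Xi_r^2/4r}$ at time $r$.

Because $\operatorname{Tr}X^2$ is constant, the law of $U$ given $Y$ up to time $r$ is $\mathbb Q^r\propto e^{\frac{\beta N}2\operatorname{Tr}(Y_rX)}\mathbb Q$. Starting from $\mathbb P$ instead, one would get $\mathbb P^r=\mathbb P_{A+Y_r,B}$. The density $d\mathbb Q^r/d\mathbb P^r$ is proportional to $d\mathbb Q/d\mathbb P$, so

$$\mathbb E\,I(\mathbb Q^r|\mathbb P^r)=I(\mathbb Q|\mathbb P)=o(N^3).$$

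For fixed $r$, the norm $\|Y_r\|$ is bounded with probability tending to one. By Lemma 8.1, the bounded matrices $M_r=\mathbb E_{\mathbb Q^r}X-\mathbb E_{\mathbb P^r}X$ satisfy $\mathbb E\|M_r\|_2^2\to0$. In its own filtration $Y$ has drift $\mathbb E_{\mathbb Q^r}X$, or $\mathbb E_{\mathbb P^r}X$ if one starts from $\mathbb P$. By Girsanov's theorem, the two laws of $Y$ have relative entropy

$$\frac{\beta N^2}4\int_0^T\mathbb E\|M_r\|_2^2\,dr=o(N^2).$$

Given $Y$, draw $U'$ from $\mathbb P^T$. Call its law $\mathbb Q'$ and put $X'=U'BU'^*$. Started from $\mathbb P$, this procedure returns $\mathbb P$. The data processing inequality therefore gives $H(\mathbb Q'|\mathbb P)=o(N^2)$.

Since $\|X'\|_2=\|X\|_2$ and $\mathbb E\|M_T\|_2^2\to0$, expanding the squares gives

$$\mathbb E\|X'-Y_T/T\|_2^2=\mathbb E\|X-Y_T/T\|_2^2+o(1)=T^{-1}+o(1).$$

Hence

$$\mathbb E\|X-X'\|_2^2\le4/T+o(1).\tag{17}$$

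**Step II: nearly equal eigenvalues.** The bound (17) does not control rotations among nearly equal eigenvalues of $B$. Fix $\eta\in(0,1)$. Cover $[-R,R]$ by $O(1/\eta)$ disjoint intervals of length at most $\eta$, whose endpoints are not atoms of $\nu$. Group the indices of $B$ accordingly, and add the $o(N)$ indices from $\nu$-null intervals to one of the other groups. This gives $k\le C/\eta$ blocks, with sizes $n_j$ of order $N$.

Let $\mathcal L$ be the corresponding product of the groups $SO(n_j)$ or $U(n_j)$. Bars will denote images in $\mathcal G/\mathcal L$. The gradient of $S$ along the $j$-th factor is at most $N\|[(U^*AU)_{jj},B_{jj}]\|_{HS}$, so its square is at most $CN^2(\eta^2n_j+o(N))$. The chain rule for entropy and the tensorised inequality (a) on the cosets give

$$H(\mathbb Q)-H(\bar{\mathbb Q})\le\sum_{j=1}^k\frac C{n_j}\Big(I(\mathbb Q|\mathbb P)+N^2\big(\eta^2n_j+o(N)\big)\Big)\le C\eta N^2+o(N^2).\tag{18}$$

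**Step III: transport on the quotient.** Put $V=U^*U'$, and let $\ell\in\mathcal L$ consist of the unitary polar factors of the diagonal blocks $V_{jj}$. For $\beta=1$ we correct each by one reflection if necessary. Then $\operatorname{Re}\operatorname{Tr}(\ell_j^*V_{jj})\ge\|V_{jj}\|_{HS}^2-2$. It follows that

$$\|U\ell-U'\|_{HS}^2\le2\sum_{j\ne j'}\|V_{jj'}\|_{HS}^2+4k.$$

Fix $\epsilon>0$. Discard the $o(N)$ added indices and those whose eigenvalue lies within $\epsilon$ of an endpoint. Their number is at most $N(e(\epsilon)+o(1))$, where $e(\epsilon)\to0$ as $\epsilon\to0$. Remaining eigenvalues in different blocks differ by at least $\epsilon$, and $\|[B,V]\|_{HS}^2=N\|X-X'\|_2^2$. So

$$\sum_{j\ne j'}\|V_{jj'}\|_{HS}^2\le N\big(\epsilon^{-2}\|X-X'\|_2^2+2e(\epsilon)+o(1)\big).$$

Geodesic distance is at most $\pi/2$ times Hilbert–Schmidt distance. With (17) we obtain

$$W_2(\bar{\mathbb Q},\bar{\mathbb Q}')^2\le CN\big(T^{-1}\epsilon^{-2}+e(\epsilon)+o(1)\big).$$

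The quotient $\mathcal G/\mathcal L$ has non-negative curvature. Moreover $I(\bar{\mathbb Q})\le I(\mathbb Q)\le CN^3$ and $H(\bar{\mathbb Q}')\le H(\mathbb Q')$. We combine (b) with (17), (18) and the identity

$$H(\mathbb Q|\mathbb P)-H(\mathbb Q'|\mathbb P)=H(\mathbb Q)-H(\mathbb Q')-\tfrac{\beta N^2}2\,\mathbb E\operatorname{tr}A(X-X').$$

The result is

$$\limsup_{N\to\infty}N^{-2}H(\mathbb Q|\mathbb P)\le C\Big(\eta+\sqrt{T^{-1}\epsilon^{-2}+e(\epsilon)}+T^{-1/2}\Big).$$

Let $T\to\infty$, then $\epsilon\to0$, then $\eta\to0$. $\square$

The generator $N^{-1}(\Delta+\nabla S\cdot\nabla)$ is normalised so that traces of words move by order one in unit time.

**Corollary 8.3.** *For all $R,\varepsilon>0$ there are $t_0$ and $N_0$ with the following property. Let $N\ge N_0$ and $\|A\|,\|B\|\le R$. Then the diffusion with this generator, started anywhere in $\mathcal G$, satisfies $H(\mathbb Q_t|\mathbb P)\le\varepsilon N^2$ for all $t\ge t_0$.*

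*Proof.* We have $\mathrm{Ric}\ge0$ and $\operatorname{Hess}S\le CN$, and $\mathcal G$ has diameter at most $\pi\sqrt N$. By (c), $H(\mathbb Q_1|\mathbb P)\le CN^2$. Afterwards the relative entropy decreases at the rate $I(\mathbb Q_t|\mathbb P)/N$. By Theorem 8.2 there is $\delta>0$ such that, for large $N$, this rate is at least $\delta N^2$ as long as $H(\mathbb Q_t|\mathbb P)>\varepsilon N^2$. Take $t_0=1+C/\delta$. $\square$

## A. Examples

**Example A.1.** Let $a=b=0$ and $t=\frac12$. Then $\rho(\xi)=\frac2\pi\sqrt{1-\xi^2}$ and $v=0$. The points $\xi\mp i\eta/2$ in (4) fill the unit disc, and the exponent equals

$$-\frac1\pi\int_{|\alpha|<1}\frac{d^2\alpha}{(z-\alpha)(w-\bar\alpha)}=\log\Big(1-\frac1{zw}\Big),$$

in agreement with the left side.

**Example A.2.** The coefficient of $z^{-2}w^{-2}$ in (4) expresses the energy through the flow at any single time:

$$\tau(ab)=\int\Big((\xi-tv_t)\big(\xi+(1-t)v_t\big)+\frac{\pi^2}3\,t(1-t)\rho_t^2\Big)\rho_t\,d\xi-\frac12 .$$

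**Example A.3.** For real $c\neq0,\pm1$, let $\tau_c$ be the tracial functional given by the free Wick rule with $\tau_c(a^2)=\tau_c(b^2)=1$ and $\tau_c(ab)=c$. Then

$$\tau_c\big((a-cb)Q\big)=(1-c^2)\sum_{Q=Q_1aQ_2}\tau_c(Q_1)\tau_c(Q_2).$$

Taking $Q=aP-Pa$ shows that $\tau_c$ solves (6) with $\theta=c/(1-c^2)$. The values $c$ and $-1/c$ give the same $\theta$ and the same semicircular marginals, but only the one with modulus below $1$ gives a positive functional. So uniqueness fails without positivity.
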